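\documentclass[12pt]{article}
\usepackage{amssymb,amsmath}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newenvironment{proof}[1][Proof]{\par\noindent{\bf #1: }}{\hfill$\square$\par\medskip}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\Sol}{\mathrm{Sol}}
\newcommand{\one}{\mathbf{1}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rank}{rank}

\begin{document}

\title{Fine-scale statistics of waves in random media:\\
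the Poisson kernel and Berry's conjecture\\ for the Anderson model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A smoothed Wigner transform keeps the coarse-scale density of a wave and discards its interference pattern. We determine the law of this pattern in a medium which is random at the scale of the wavelength, namely the Anderson model on $\Z^d$. The disorder is fixed and need not be small. The only spectral assumption is that the energy lies in the absolutely continuous spectrum.

We prove that the Green matrix of a large closed sample, at a real energy and with any real boundary condition, converges locally to a matrix Cauchy law. Equivalently, local scattering matrices obey the Poisson kernel of the circular orthogonal ensemble.

Berry's random wave conjecture follows for the locally normalized eigenfunctions, with a non-degenerate limit and no loss of mass. In particular their smoothed Wigner transforms factor into a local intensity and a deterministic profile.
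\end{abstract}

\tableofcontents

\section{Introduction and statement of the main results}

Phase-space homogenization replaces an oscillating wave by a smooth density of positions and wavenumbers. Athanassoulis, Mauser and Paul \cite{AMP} derived exact equations for such a density, the smoothed Wigner transform (SWT), and showed that these can be truncated when the potential varies slowly over a wavelength. Closed descriptions are also available for periodic media \cite{GMMP} and in the limit of vanishing disorder \cite{RPK,EY}.

When the medium is random at the scale of the wavelength and the disorder is fixed, there is no small parameter. One would still like to know the smoothed density, and also the interference pattern that the smoothing removes. Physics offers two predictions. The first is that the response of a closed sample follows the Poisson kernel of random matrix theory \cite{MPS,Br}. The second is Berry's conjecture \cite{Be}, which was formulated in terms of locally averaged Wigner functions: delocalized eigenfunctions should look locally like Gaussian random waves. We prove both for the Anderson model, throughout its absolutely continuous spectrum.

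\subsection{The Green function of a closed sample}

Let $d\geqslant2$ and
\[
H=A+V\quad\text{on }\ell^2(\Z^d),\qquad (A\psi)(x)=\sum_{|y-x|_1=1}\psi(y).
\]
The $V_x$ are independent, with a common bounded density $\rho$, and $\EE\log(2+|V_0|)<\infty$. Put $G^\eta=(H-E-i\eta)^{-1}$. For almost every $E$ the following holds almost surely: the spectral measures of $H$ at all pairs of sites are differentiable at $E$, and the limits
\[
G(x,y)=\lim_{\eta\downarrow0}G^\eta(x,y),\qquad M(x,y)=\Im G(x,y)
\]
are finite. Let $\cE$ be the set of those such energies for which $\bar m=\EE M(0,0)>0$. It is an essential support of the absolutely continuous spectrum. By \cite{OA}, it has positive measure when $d\geqslant3$ and $\rho$ is uniform on a sufficiently short interval. We do not use that result in the proofs.

Let $B_L=[-L,L]^d\cap\Z^d$ and $N=|B_L|$. Let $H_L$ be the restriction of $H$ to $B_L$, plus any deterministic real symmetric matrix supported on the sites $|x|_\infty=L$. This covers Dirichlet, Neumann and periodic conditions. The Green function $\cG_L=(H_L-E)^{-1}$ exists almost surely and is real. We write $\tau_x$ for translation by $x$.

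\begin{theorem}[Matrix Cauchy law]\label{thmA}
Let $E\in\cE$, let $\Lambda\subset\Z^d$ have $n$ points, and let $x$ be uniform in $B_L$. As $L\to\infty$,
\begin{equation}\label{cauchy}
\big(\tau_xV,\ \cG_L|_{x+\Lambda}\big)\ \longrightarrow\ \big(V,\ \Re G_\Lambda+M_\Lambda^{1/2}\,K\,M_\Lambda^{1/2}\big)
\end{equation}
in law. Here $K$ is a real symmetric $n\times n$ matrix, independent of $V$, with density proportional to $\det(1+K^2)^{-(n+1)/2}$.
\end{theorem}

The Cayley transform of $K$ belongs to the circular orthogonal ensemble. Thus the scattering matrix of $n$ leads attached at $x+\Lambda$ follows the Poisson kernel, with parameter given by the infinite medium. For periodic conditions one may take $x=0$.

This law has been derived for random matrix ensembles \cite{Br,FKN}. For disordered metals its justification rests on the non-linear $\sigma$-model \cite{Br}. Aizenman and Warzel \cite{AW1} showed that the \emph{scalar} Cauchy law follows from shift invariance in the energy, and holds even for Poisson spectra. The random matrix content of (\ref{cauchy}) therefore lies in the case $n\geqslant2$.

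\subsection{Eigenfunctions and their smoothed Wigner transforms}

The \emph{Gaussian wave} $\gamma=\gamma_E$ is the real field which, given $V$, is centered Gaussian with covariance $M$. It solves $(H-E)\gamma=0$. Let $(E_j,\psi_j)$ be the eigenvalues and real normalized eigenfunctions of $H_L$.

\begin{theorem}[Berry's conjecture]\label{thmB}
Let $I\subset\cE$ be a bounded Borel set, and $F$ a bounded continuous function of finitely many coordinates of $(V,\psi)$. Put
\[
F_j(x)=F\big(\tau_xV,\ \psi_j(x+\cdot)/\psi_j(x)\big),\qquad \bar F(E)=\EE F\big(V,\gamma_E/\gamma_E(0)\big),
\]
with $F_j(x)=0$ if $\psi_j(x)=0$. As $L\to\infty$,
\begin{gather}
\frac1N\,\EE\sum_{E_j\in I}\Big|\frac1N\sum_{x}F_j(x)-\bar F(E_j)\Big|\longrightarrow0,\label{berry1}\\
\frac1N\,\EE\sum_{E_j\in I}\sum_x\psi_j(x)^2F_j(x)\longrightarrow\frac1\pi\int_I\EE\Big[\gamma_E(0)^2F\big(V,\gamma_E/\gamma_E(0)\big)\Big]dE.\label{berry2}
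\end{gather}
\end{theorem}

By (\ref{berry1}), most eigenfunctions are Gaussian waves around most sites. By (\ref{berry2}), the same is true where their mass lies.

The lattice version of the SWT of \cite{AMP} is
\[
\tilde W[\psi](x,k)=\sum_{p,q}e^{-2\pi ik(p-q)-\frac\pi2\sigma_k^2|p-q|^2}\,w\Big(\frac{p+q}2-x\Big)\psi(p)\psi(q),
\]
where $x\in\R^d$, $k\in\mathbb T^d$ and $w(x)=(\sqrt2/\sigma_x)^de^{-2\pi|x|^2/\sigma_x^2}$.

\begin{corollary}[Coarse-scale closure]\label{corC}
Fix $\sigma_k>0$. Let $n_j(x)=\int\tilde W[\psi_j](x,k)\,dk$ and $m_E(k)=\bar m^{-1}\sum_ye^{-2\pi iky-\pi\sigma_k^2|y|^2/2}\,\EE M(0,y)$. Then
\[
\lim_{\sigma_x\to\infty}\limsup_{L\to\infty}\frac1N\,\EE\sum_{E_j\in I}\big\|\tilde W[\psi_j](x,k)-n_j(x)\,m_{E_j}(k)\big\|_{L^1(\R^d\times\mathbb T^d)}=0 .
\]
\end{corollary}

The closest earlier results concern tree-like graphs. There, absolutely continuous spectrum implies quantum ergodicity under expansion and moment assumptions \cite{AS}. Backhausz and Szegedy \cite{BS} proved that almost eigenvectors of random regular graphs converge locally to a multiple of the Gaussian wave, possibly the zero multiple. See \cite{DM} for graphs of finite cone type. On $\Z^d$, delocalization and bulk universality are obtained in \cite{WD} when the disorder is weak in terms of the size of the box. To our knowledge, Theorems \ref{thmA} and \ref{thmB} are new at fixed disorder.

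\medskip\noindent{\bf Remark:} {\em The results are local. We do not prove that $n_j$ is constant across the whole box, nor that the full spectrum of $H_L$ has GOE statistics.}

\subsection{Proofs}

Theorem \ref{thmA} is proved in Section \ref{sec5}, and Theorem \ref{thmB} and Corollary \ref{corC} in Section \ref{sec6}. They rest on two results of independent interest.

The first is Theorem \ref{rigid}: stationary solutions of $H\psi=E\psi$ are jointly Gaussian. The idea of adding a Gaussian wave and using a counting argument comes from \cite{BS}. The comparison of surface and volume in Lemma \ref{free} follows Lanford and Ruelle \cite{LR}, and the use of rank-one perturbations in Lemma \ref{rellich} is in the spirit of \cite{JL}. The new step is that one ergodic average can be computed with the outgoing or with the incoming Green function, and the two answers must agree.

The second is a large-scale Harnack inequality, Theorem \ref{harnack}. It prevents the amplitude of a wave from drifting to $0$ or $\infty$ across scales. If it did, the local shape of the wave would be more sensitive to the potential than a change of variables allows.

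\subsection{Organization of the paper}

Section \ref{sec2} collects notation and standard estimates. Section \ref{sec3} classifies stationary solutions. Section \ref{sec4} proves the Harnack inequality and deduces that the field of a distant source is Gaussian. In Section \ref{sec5} we express the Green function through such fields and identify its law. Section \ref{sec6} treats eigenfunctions.

\section{Definitions and notations}\label{sec2}

Until Section \ref{sec6}, the energy $E\in\cE$ is fixed. We write $a_rf(x)$ for the average of $f$ over $x+B_r$, and $\langle f\rangle=\lim_ra_rf(0)$. The Hilbert--Schmidt and trace norms are $\|\cdot\|_2$ and $\|\cdot\|_1$.

To \emph{resample at $y$} is to replace $V_y$ by an independent copy $V'_y=V_y+\lambda$. Let $\Gamma$ be $G^\eta$, or $(H_L-E-iD)^{-1}$ with $D\geqslant0$ diagonal and deterministic. Let $\psi$ be a column of $\Gamma$. Then
\begin{equation}\label{res}
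\Gamma'=\Gamma-t\,\Gamma(\cdot,y)\Gamma(y,\cdot),\qquad\psi'=\psi-t\,\psi(y)\Gamma(\cdot,y),\qquad t=\frac\lambda{1+\lambda\Gamma(y,y)}.
\end{equation}
Moreover $\Gamma(y,y)=1/(V_y-\zeta)$, where $\Im\zeta\geqslant0$ and $\zeta$ does not depend on $V_y$. We use the standard bounds \cite{AW2}
\begin{equation}\label{weg}
\PP(|\Gamma(x,y)|>s)\leqslant\frac Cs,\qquad\EE\Im\Gamma(x,x)\leqslant\pi\|\rho\|_\infty,\qquad\EE\tr\one_I(H_L)\leqslant\|\rho\|_\infty|I|N .
\end{equation}
For $x\neq y$ the first one follows from $|\Gamma(x,y)|^2=|\Gamma'(x,x)-\Gamma(x,x)|\,|\lambda^{-1}+\Gamma(y,y)|$. The bounds also hold for restrictions to subsets. By the Schur complement formula, $1/\Gamma(y,y)$ is therefore tight too, for $y$ away from the boundary and $D(y)$ bounded.

By the Combes--Thomas estimate, entries of $G_L^\eta=(H_L-E-i\eta)^{-1}$ far from the boundary approach those of $G^\eta$. The same holds, in probability, for bounded piecewise continuous functions of $H_L$ vanishing at infinity.

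The law of $(V,\Gamma,\psi)$ is preserved by (\ref{res}). This \emph{resampling invariance} passes to weak limits. If $\omega',\omega''$ are independent resamplings of $\omega$ at the same site, then $(\omega',\omega'')$ has the law of $(\omega,\omega')$. In particular this pair is exchangeable, and:
\begin{itemize}
\item[(R1)] a quantity unchanged by resampling at $y$ is independent of $V_y$;
\item[(R2)] $\PP(\omega\in\cA,\ \omega'\in\cA)\geqslant\PP(\cA)^2$ for every event $\cA$.
\end{itemize}

A \emph{stationary system} is a standard probability space with a measure preserving action of $\Z^d$, carrying a covariant field $V$ with the product law above. Its invariant $\sigma$-field $\cI$ is independent of $V$, since that law is ergodic. A \emph{stationary solution} is a covariant real field $\psi$ with $(H-E)\psi=0$. It is \emph{tempered} if
\[
L^{-d}\sum_{x\in\partial B_L}\log(2+|\psi(x)|)\to0
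\]
in probability along some sequence $L\to\infty$. Here $\partial B_L$ is the outer boundary. This holds if $\EE\log(2+|\psi(0)|)<\infty$. We use the same terms for $\R^k$-valued fields.

\section{Stationary solutions}\label{sec3}

\subsection{Unique continuation and non-radiating sources}

Let $O_R=\{|x|_1\leqslant R\}$ and $S_R=\{|x|_1=R\}$. Let $\Sol_R$ be the space of real functions on $O_R$ which solve $(H-E)h=0$ on $O_{R-1}$. A \emph{side} is a maximal subset of $O_R\cap\{x_1x_2\neq0\}$ on which $x_3,\dots,x_d$, the sum $|x_1|+|x_2|$ and the signs of $x_1,x_2$ are fixed. The sides are segments in the directions $e_1\pm e_2$, and there are $|S_R|+O(R^{d-2})$ of them.

\begin{lemma}[Unique continuation]\label{uc}
(a) If $u$ has finite support and $(H-E)u$ is supported in $O_R$, then $u$ is supported in $O_{R-1}$. Moreover $\dim\Sol_R=|S_R|$.

(b) For any $Y=(Y_1,\dots,Y_k):O_R\to\R^k$,
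\[
\dim\big(Y_1\Sol_R+\dots+Y_k\Sol_R\big)\geqslant\sum_{\text{sides }\ell}\rank(Y|_\ell)-C_kR^{d-2}.
\]
\end{lemma}

\begin{proof}
(a) Among the points of the support of $u$ with largest $|x|_1$, take one with largest $|x_1|$, say with $x_1\geqslant0$. Then $(H-E)u(x+e_1)=u(x)\neq0$. This gives the first claim, and shows that $H-E$ is injective on finitely supported functions. Since $\Sol_R$ is the orthogonal complement of $(H-E)\R^{O_{R-1}}$, the second claim follows.

(b) We bound the dimension of the space of $h\in\Sol_R^k$ with $Y\cdot h=0$ on $O_R$. Requiring $h=0$ where $|x_1|+|x_2|\leqslant1$ costs $O(R^{d-2})$ dimensions. The other sites form planar diamonds, on which $x_3,\dots,x_d$ and $j=|x_1|+|x_2|\geqslant2$ are fixed. Order them by increasing $|x|_1$, and then by increasing $j$.

Suppose that $h$ vanishes on all diamonds before a given one. The equations at the sites of the same plane with $|x_1|+|x_2|=j-1$ then involve only the given diamond. They force $h$ to alternate between $c$ and $-c$ along each side $\ell$, for some $c\in\R^k$ with $c\cdot Y=0$ on $\ell$. If $h$ vanishes on the four sides, they force it to vanish at the corners. So each side adds at most $k-\rank(Y|_\ell)$ dimensions. Subtracting the total from $k|S_R|$ gives (b).
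\end{proof}

\begin{lemma}[Non-radiating sources]\label{rellich}
(a) $G(0,y)\to0$ in probability as $|y|\to\infty$.

(b) For finite $\Lambda$, the rank of $M_\Lambda$ is deterministic, and it increases by one when a sufficiently distant site is added. Almost surely $M(0,0)>0$.

(c) Almost surely, a finitely supported $f$ satisfies $Mf=0$ if and only if $f=(H-E)u$ with $u$ finitely supported. Hence, given $V$, the field $\gamma|_{O_R}$ has a density on $\Sol_R$.
\end{lemma}

\begin{proof}
(a) Resample at $y$. Since $G(0,0)$ is a measurable function of independent variables, $G'(0,0)-G(0,0)\to0$ in probability as $|y|\to\infty$. This difference equals $-tG(0,y)^2$, and $t\neq0$ has a law which does not depend on $y$.

(b) From $\Im G^\eta=\eta G^\eta G^{\eta*}$ we get $M'=TMT^*$, where $T=1-tG\delta_y\delta_y^*$. So $M'_\Lambda$ is rational in $\lambda$, and its rank is constant off a finite set. The rank is thus almost surely unchanged by resampling at any site. By the zero-one law it is deterministic. Since $\bar m>0$, this gives $M(0,0)>0$. By (a), the rank on $\Lambda\cup\{y\}$ exceeds that on $\Lambda$ with probability tending to one as $|y|\to\infty$. It therefore does so almost surely for all distant $y$.

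(c) Take such a $y$, resample there, and let $f$ be supported in $\Lambda$. Then $M'f=0$ if and only if $T^*f=f-\bar t\,(\bar Gf)(y)\delta_y$ is in the kernel of $M$. By (b) this means that $Mf=0$ and $(\bar Gf)(y)=0$. But $M'_\Lambda$ and $M_\Lambda$ have the same rank. So $Mf=0$ implies that $u=Gf=\bar Gf$ vanishes at all distant $y$, and $f=(H-E)u$. The converse follows from $G(H-E)u=u$. The last claim now follows from Lemma \ref{uc}(a).
\end{proof}

Since $M(x,y)^2\leqslant M(x,x)M(y,y)$ and $\bar m<\infty$, part (a) and a truncation give
\begin{equation}\label{decay}
\EE|M(0,y)|\to0,\qquad|B_r|^{-1}\|M_{B_r}\|_2\to0\quad\text{in probability}.
\end{equation}
By the Gaussian Poincar\'e inequality, spatial averages of smooth local functions of $\gamma$ then have vanishing conditional variance. So adjoining independent Gaussian waves to an ergodic system keeps it ergodic. For the same reason $(V,\gamma)$ is ergodic under each non-zero translation.

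\subsection{Classification}

\begin{theorem}[Stationary solutions are Gaussian]\label{rigid}
Let $\psi=(\psi_1,\dots,\psi_k)$ be a tempered stationary solution. Given $V$ and $\cI$, it is a centered Gaussian field, with
\[
\EE[\psi_i(x)\psi_j(y)\mid V,\cI]=Q_{ij}M(x,y),\qquad Q_{ij}=\langle\psi_i\psi_j\rangle/\bar m<\infty.
\]
\end{theorem}

By ergodic decomposition we may assume that the system is ergodic. Let $\gamma_1,\dots,\gamma_k$ be Gaussian waves, independent of each other and of $\psi$ given $V$. Put $Y_i=\psi_i+\gamma_i$, and let $\nu$ be the law of $(V,Y)$.

Fix $R$ and write $\Lambda=O_R$, $S=S_R$. Let $\cN(V_\Lambda)$ be the Schur complement of $(H-E)_\Lambda$ onto $S$. Its derivative in a direction $D\in\R^\Lambda$ is given by
\begin{equation}\label{dtn}
h|_S\cdot(\partial_D\cN)\,h'|_S=\sum_{x\in\Lambda}D(x)h(x)h'(x),\qquad h,h'\in\Sol_R .
\end{equation}
Let $\cO$ be the $\sigma$-field of the outside data, that is, of $V$ off $O_R$ and $Y$ off $O_{R-1}$. By the equation on $S$, the Cauchy data $\Phi=Y|_S$ and $\Psi=\cN(V_\Lambda)\Phi$ are $\cO$-measurable.

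Consider the reference model in which $\Phi$ is standard Gaussian and independent of $V_\Lambda$. Let $\varpi=\varpi(\,\cdot\mid\Phi,\Psi)$ be the conditional law of $V_\Lambda$ given $(\Phi,\Psi)$ in that model. By Lemma \ref{rellich}(c) it is defined $\nu$-almost surely.

\begin{lemma}[Local freedom of the potential]\label{free}
Under $\nu$, the conditional law of $V_\Lambda$ given $\cO$ is absolutely continuous with respect to $\varpi$.
\end{lemma}

\begin{proof}
\emph{Step 1: independent boundary values.} Let $B=B_L$ be a large cube. Under the law $\mathbb Q$, let the boundary values $b:\partial B\to\R^k$ be independent standard Cauchy variables, independent of $V$, and let $Y$ solve the Dirichlet problem in $B$. Eliminating $B\setminus\Lambda$ gives
\[
(\Sigma+\cN(V_\Lambda))\Phi=Tb,
\]
where $\Sigma$ and $T$ depend only on $V$ off $\Lambda$.

The map $T$ is onto. Indeed, suppose $T^*\varphi=0$. Let $u$ solve the equation in $B\setminus\Lambda$, with $u=\varphi$ on $S$ and $u=0$ on $O_{R-1}$ and outside $B$. Then $(H-E)u$ is supported in $\Lambda$, so $\varphi=0$ by Lemma \ref{uc}(a).

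Complete $Tb$ to a system of linear coordinates for $b$, and replace $Tb$ by $\Phi$. The Jacobian is $|\det(\Sigma+\cN)|^k$. The density of $b$ depends on $V_\Lambda$ only through $Tb=\Sigma\Phi+\Psi$. Hence, under $\mathbb Q$, the law of $V_\Lambda$ given the outside data is proportional to
\begin{equation}\label{tilt}
|\det(\Sigma+\cN(V_\Lambda))|^k\,\varpi(dV_\Lambda\mid\Phi,\Psi).
\end{equation}
The same holds for translates of $\Lambda$ inside $B$.

As $\Sigma$ varies, these determinants stay in a finite-dimensional space of functions, spanned by the minors of $\cN$. The elements of that space with norm one in $L^k(\varpi)$ form a compact set. So, for fixed $(\Phi,\Psi)$, the probability measures of the form (\ref{tilt}) are absolutely continuous with respect to $\varpi$, \emph{uniformly in} $\Sigma$.

\emph{Step 2: an unlikely local event.} Suppose that the lemma fails. Let $\nu'$ be the law obtained from $\nu$ by keeping the outside data and drawing $V_\Lambda$ from $\varpi$. Some $\nu'$-null event has $\nu$-measure greater than $4p>0$. Define $\delta$ by $\delta^p=1/4$.

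For each $\varepsilon>0$ there is an event $\cA$, depending on $(V,Y)$ in some $O_r$ with $r>R$, such that $\nu(\cA)\geqslant4p$ and $\nu'(\cA)\leqslant p\varepsilon$. Remove from $\cA$ the outside data for which $\varpi(\cA)>\varepsilon$. Remove also the Cauchy data for which some probability measure (\ref{tilt}) gives mass more than $\delta$ to a set of $\varpi$-measure at most $\varepsilon$. For small $\varepsilon$ we are left with $\nu(\cA)\geqslant2p$, while the $\mathbb Q$-probability of $\cA$ given the outside data is at most $\delta$.

Place $n\geqslant c_rL^d$ well separated translates of $O_r$ in $B$. Each translate of $\cA$ is determined by the outside data of each of the others. By successive conditioning,
\begin{equation}\label{unlikely}
\mathbb Q(\text{at least $pn$ translates of $\cA$ occur})\leqslant2^n\delta^{pn}=2^{-n}.
\end{equation}

\emph{Step 3: surface against volume.} Draw $(V,Y)$ from $\nu$. Let $b$ be $Y|_{\partial B}$ plus independent noise, uniform on $[-L^{-3d},L^{-3d}]$ in each coordinate. Let $\tilde Y$ solve the Dirichlet problem with data $b$.

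By (\ref{weg}), $\|(H|_B-E)^{-1}\|\leqslant L^{d+1}$ with probability tending to one, and then $\tilde Y-Y$ is uniformly small. Given $V$, this difference is independent of $Y$, and $Y|_{O_r}$ has a density on $\Sol_r^k$. By continuity of translations in $L^1$, each translate of $\cA$ holds for $(V,\tilde Y)$ with probability at least $2p-o(1)$. So at least $pn$ of them hold with probability at least $p-o(1)$.

On the other hand, $Y$ is tempered. Along a sequence of $L$, and after discarding an event of probability $o(1)$, the law of $(V,b)$ therefore has density at most $e^{o(L^d)}$ with respect to $\mathbb Q$. This contradicts (\ref{unlikely}).
\end{proof}

\begin{lemma}[Solutions determined by $Y$]\label{factor}
Let $\xi$ be a square integrable stationary solution which is a function of $(V,Y)$. Almost surely, on each line in a direction $e_i\pm e_j$, $i\ne j$, the field $\xi$ is a linear combination of $Y_1,\dots,Y_k$.
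\end{lemma}

\begin{proof}
\emph{Step 1: outgoing equals incoming.} The operator $\mathsf HF=\sum_{|e|_1=1}F\circ\tau_e+V_0F$ is self-adjoint on $L^2(\nu)$. We identify $F$ with the field $x\mapsto F\circ\tau_x$, on which $\mathsf H$ acts as $H$. Let $\Pi$ be the projection onto $\ker(\mathsf H-E)$. For bounded local $F$ and $z=E\pm i\eta$, the spectral theorem gives
\[
F_z=(E-z)(H-z)^{-1}F\ \longrightarrow\ \Pi F\quad\text{in $L^2(\nu)$ as $\eta\downarrow0$},
\]
for both signs.

Let $(V,Y)$ and $(V',Y')$ be conditionally independent copies given $\cO$. The fields $F'-F$ and $V'-V$ have finite support, and
\[
F'_z-F_z=(H-z)^{-1}\big[(E-z)(F'-F)-(V'-V)F'_z\big].
\]
Let $\eta\downarrow0$, and then let $F\to\xi$ in $L^2(\nu)$. With $s=(V-V')\xi'$, the two signs give
\[
\xi'-\xi=Gs=\bar Gs .
\]
Hence $Ms=0$. By Lemmas \ref{rellich}(c) and \ref{uc}(a), $\xi'-\xi$ is supported in $O_{R-1}$. Therefore the Cauchy data $\varphi=\xi|_S$ and $\cN(V_\Lambda)\varphi$ are $\cO$-measurable.

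\emph{Step 2: differentiation.} The rational map $(v,\Phi)\mapsto(\Phi,\cN(v)\Phi)$ has constant rank on an open set of full measure. So $\varpi$ is absolutely continuous with respect to volume on its fibre, whose tangent space is $\{D:(\partial_D\cN)\Phi=0\}$. By Lemma \ref{free}, so is the law of $V_\Lambda$ given $\cO$. By Step 1, that law is carried by a level set of $v\mapsto\cN(v)\varphi$.

A smooth function has zero derivative at almost every point of a level set. Hence $(\partial_D\cN)\Phi=0$ implies $(\partial_D\cN)\varphi=0$. By (\ref{dtn}), this says
\[
\xi\,\Sol_R\subset Y_1\Sol_R+\dots+Y_k\Sol_R .
\]

\emph{Step 3: counting.} The right side has dimension at most $k|S_R|$. Apply Lemma \ref{uc}(b) to $(Y,\xi)$. The average rank of $(Y,\xi)$ over the sides is then at most $k+O(1/R)$. By Lemma \ref{rellich}(b), $Y$ alone has rank $k$ on all sufficiently long segments. Take expectations, use stationarity and let $R\to\infty$. It follows that $(Y,\xi)$ has rank exactly $k$ on every line in the directions $e_1\pm e_2$. The other directions are treated in the same way.
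\end{proof}

\begin{proof}[Proof of Theorem \ref{rigid}]
Lemma \ref{factor} applies to $\xi_i=\EE[\gamma_i\mid V,Y]$. Suppose that we know that $\xi=\Theta Y$ for a deterministic matrix $\Theta$. For finitely supported $f=(f_1,\dots,f_k)$ put $\phi(f)=\EE[e^{if\cdot Y}\mid V]$. Gaussian integration by parts gives
\[
\EE[(\Theta Y)_j(x)\,e^{if\cdot Y}\mid V]=\EE[\gamma_j(x)\,e^{if\cdot Y}\mid V]=i\,(Mf_j)(x)\,\phi(f).
\]
Taking $f$ small shows that $\Theta$ is invertible, so $Y$ is square integrable. Integrating along rays, we find $\phi(f)=\exp\big(-\frac12\sum(\Theta^{-1})_{ij}\,f_i\cdot Mf_j\big)$. Divide by the characteristic function of $\gamma$. Then $\psi$ is Gaussian given $V$, with a covariance of the form $Q\otimes M$. The ergodic theorem identifies $Q$.

It remains to find $\Theta$. Let $k=1$. By Lemma \ref{factor}, $\theta=\xi/Y$ is constant on the even and on the odd sublattice. The equations for $\xi$ and $Y$ give $(V_x-E)Y(x)(\theta(x)-\theta(x+e_1))=0$. So $\theta$ is constant, and deterministic by ergodicity. This proves the theorem for $k=1$.

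For general $k$, it follows that each fixed linear combination of $Y_1,\dots,Y_k,\xi_i$ is a constant multiple of a Gaussian wave. It is therefore ergodic along the direction $e_1-e_2$. By polarization, the averaged Gram matrix of these $k+1$ fields along such a line equals their covariance matrix. By Lemma \ref{factor} this matrix is singular, while its $Y$-block is not. So $\xi_i$ is a deterministic combination of the $Y_j$.
\end{proof}

\begin{corollary}[Stationary kernels]\label{scalar}
Let $\mathcal K(x,y)$ be a covariant real symmetric kernel on a stationary system, with $(H-E)\mathcal K=0$ and $0\leqslant\mathcal K\leqslant2M$ as forms. Then $\mathcal K=cM$ for a random constant $c$.
\end{corollary}

\begin{proof}
Adjoin conditionally independent Gaussian fields $\psi_1,\psi_2,\dots$ with covariance $\mathcal K$. The average of $\psi_i(x)\psi_j(x)-\delta_{ij}\mathcal K(x,x)$ over $B_r$ has conditional mean zero and variance at most $8|B_r|^{-2}\|M_{B_r}\|_2^2$. By (\ref{decay}), the matrix $Q$ of Theorem \ref{rigid} is $c$ times the identity. So $n^{-1}\sum_{i\leqslant n}\psi_i(x)\psi_i(y)$ converges both to $\mathcal K(x,y)$ and to $cM(x,y)$.
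\end{proof}

\section{The field of a distant source}\label{sec4}

\subsection{A local estimate}

Let $y_L$ be any non-boundary site of $B_L$, and put $\psi=\cG_L(\cdot,y_L)$ and $u=\log|\psi|$. Almost surely $\psi$ does not vanish at non-boundary sites. Indeed, the relevant cofactor is a non-zero polynomial in $V$, as one sees by sending the potential to infinity off a shortest path.

\begin{lemma}[Neighbouring sites]\label{local}
For neighbours $x,x'$ at distance at least $5$ from $y_L$ and from the boundary,
\[
\EE\log^-|\cG_L(x,x')|\leqslant C,\qquad\EE|u(x)-u(x')|\leqslant C .
\]
\end{lemma}

\begin{proof}
Let $U$ be the set of other neighbours of $x$ and $x'$. Take the Schur complement of $H_L-E$ onto $U\cup\{x,x'\}$, and write $\cG_L(x,x')$ as a cofactor divided by the determinant. By (\ref{weg}), the determinant has $\EE\log^+|\det|\leqslant C$. The cofactor is affine in each $V_z$, $z\in U$, and the coefficient of their product is $\pm1$. Since $\inf_a\EE\log|V_0-a|>-\infty$, successive integration gives $\EE\log|\text{cofactor}|\geqslant-C$. With (\ref{weg}), this proves the first bound.

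Now resample at $x$. By (\ref{res}), $\psi'(x')/\psi'(x)=\alpha+\beta\lambda$, where $\alpha\,\cG_L(x,x)-\beta=\cG_L(x',x)$. Hence
\[
\EE\log^-|\alpha+\beta\lambda|\leqslant C+\EE\log^-\max(|\alpha|,|\beta|)\leqslant C+\EE\log^-\frac{|\cG_L(x',x)|}{1+|\cG_L(x,x)|}\leqslant C'.
\]
Exchanging $x$ and $x'$ gives the second bound.
\end{proof}

\subsection{The Harnack inequality}

The weights $\eta|G_L^\eta(x,y)|^2$ sum over $y$ to $\Im G^\eta_L(x,x)$. They describe where a wave emitted at $x$ is absorbed. The next result says that $|\psi|$ has the same order of magnitude there as at $x$, however weak the absorption is.

\begin{theorem}[Large-scale Harnack inequality]\label{harnack}
\[
\lim_{T\to\infty}\limsup_{\eta\downarrow0}\limsup_{L\to\infty}\ \frac\eta N\,\EE\sum_{x,y}|G_L^\eta(x,y)|^2\,\one\{|u(x)-u(y)|>T\}=0 .
\]
\end{theorem}

\begin{proof}
Boundary sites contribute $o(1)$ as $L\to\infty$. Write $\|\cdot\|_{(T)}$ for the Hilbert--Schmidt norm of the part of a matrix where $|u(x)-u(y)|>T$. For a non-negative random quantity $\Xi$ write
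\[
[\Xi]=\limsup_{\eta\downarrow0}\limsup_{L\to\infty}\frac{\EE\,\Xi}{\eta N}.
\]
We have to show that $[\eta^2\|G_L^\eta\|_{(T)}^2]\to0$.

Fix $0<\kappa<1$ and a set $\Lambda\ni0$ of $m$ points. Select each block $z+\Lambda\subset B_L$ with probability $q=\eta/(\kappa m)$, independently of the others and of $V$. Let $I$ be the set of pairs $(z,a)$ with $z$ selected and $a\in\Lambda$. We regard $(z,a)$ as located at $z+a$. Put
\[
F\delta_{(z,a)}=\sqrt\kappa\,\delta_{z+a},\qquad X=F^*\cG_LF,\qquad\phi(s)=\frac s{1-is}.
\]
For self-adjoint $X,X'$ we have $\phi(X)-\phi(X')=(1-iX)^{-1}(X-X')(1-iX')^{-1}$. In terms of singular values this gives
\begin{equation}\label{lip}
\|\phi(X)-\phi(X')\|_2^2\leqslant4\,\Delta(X-X'),\qquad\Delta(Z)=\sum_j\min(1,s_j(Z)^2).
\end{equation}
Note that $\Delta(Z)$ is bounded by each of $\rank Z$, $\|Z\|_1$ and $\|Z\|_2^2$.

\emph{Step 1: a Jacobian bound.} Call a selected block \emph{regular} if it meets no other selected block, and if the smallest box containing it is at distance at least $5$ from $y_L$ and from the boundary. The number of irregular blocks has $[\,\cdot\,]=0$.

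On the regular blocks consider the angles $\theta_{z,a}=\arctan(\psi(z+a)/\psi(z))$, $a\neq0$. Let $\cJ$ be their Jacobian matrix with respect to the potentials in these blocks. Its entries are $-\ell_i(\cG_L(\cdot,j))\psi(j)$. Here $\ell_i$ is the differential of $\theta_i$ with respect to $\psi$. It vanishes on every vector with the same angle $\theta_i$ as $\psi$.

Take a square minor, with rows $I_1$ and columns $I_2$, which is non-zero at $V$. Suppose that $\tilde V$ agrees with $V$ off $I_2$ and gives the same angles in $I_1$. Then $\tilde\psi-\psi=\cG_Ls$, where $s=(V-\tilde V)\tilde\psi$ is supported in $I_2$, and $\ell_i(\cG_Ls)=0$ for $i\in I_1$. So $s=0$, $\tilde\psi=\psi$ and $\tilde V=V$. The map $V_{I_2}\mapsto\theta_{I_1}$ is thus injective where the minor is non-zero. Given the selection, the change of variables formula yields
\[
\EE|\text{minor}|\leqslant(\pi\|\rho\|_\infty)^{|I_2|}.
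\]
By the Cauchy--Binet formula, $\det(1+\cJ\cJ^*)^{1/2}$ is at most the sum of the absolute values of all minors. Hence $\EE\log\det(1+\cJ\cJ^*)\leqslant C\,\EE|I|$.

Let $\Pi$ project $\R^I$ onto the vectors which vanish on irregular blocks and are orthogonal to $\psi$ on each regular block. Let $p$ be the diagonal matrix equal to $\|\psi|_{z+\Lambda}\|$ on the regular block $z$, and to $1$ elsewhere. Put $\tilde X=\Pi X\Pi$. Then $p^{-1}\tilde Xp=C_1\cJ C_2$, where $C_1,C_2$ are block diagonal. Their blocks have norm at most $C_me^{\omega_z}$, with $\omega_z$ the oscillation of $u$ on $z+\Lambda$. Lemma \ref{local} gives $\EE\omega_z\leqslant C_\Lambda$. Therefore
\begin{equation}\label{logdet}
\Xi=\log\det\big(1+|p^{-1}\tilde Xp|^2\big)+4|I|\qquad\text{satisfies}\qquad[\Xi]\leqslant C_{\Lambda,\kappa}.
\end{equation}

\emph{Step 2: from determinants to entries.} Let $W=\phi(\tilde X)$, a symmetric contraction. Put $Z_{ij}=\overline{W_{ji}}\,\one\{p_j\leqslant e^{-T}p_i\}$. For $|t|=e^T$ we have $\|-i+tp^{-1}Zp\|_2^2\leqslant4|I|$. We also have
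\[
\det(1-i\tilde X)\det(1+tWZ)=\det\big(1+p^{-1}\tilde Xp\,(-i+tp^{-1}Zp)\big).
\]
Use $|\det(1-i\tilde X)|\geqslant1$ and $|\det(1+UU')|^2\leqslant\det(1+|U|^2)\det(1+|U'|^2)$. They give $\log|\det(1+tWZ)|\leqslant\Xi/2$.

By Jensen's formula, at most $\Xi/T$ eigenvalues of $WZ$ exceed $e^{-T/2}$ in modulus. The squared moduli of all its eigenvalues sum to at most $\|Z\|_2^2$. Hence
\[
\|Z\|_2^2=\tr WZ\leqslant|I|e^{-T/2}+(\Xi/T)^{1/2}\|Z\|_2,
\]
and $\|Z\|_2^2\leqslant C\,\Xi/T$.

Now $\|W\|_{(3T)}^2$ is at most $2\|Z\|_2^2$ plus twice the number of indices in regular blocks with $\omega_z+\log m>T$. Also $[\rank(X-\tilde X)]\leqslant2/(\kappa m)$. By Markov's inequality, (\ref{lip}) and (\ref{logdet}),
\begin{equation}\label{step2}
\big[\|\phi(X)\|_{(3T)}^2\big]\leqslant\frac{C_{\Lambda,\kappa}}T+\frac C{\kappa m}.
\end{equation}

\emph{Step 3: dilute absorption imitates uniform absorption.} Fix $0<\varepsilon<1$ and put
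\[
P=\one\{\varepsilon\eta\leqslant|H_L-E|\leqslant\eta/\varepsilon\},\qquad D=\eta\,\cG_LP,\qquad g=\cG_L\one\{|H_L-E|>\eta/\varepsilon\}.
\]
Let $L\to\infty$ and then $\eta\downarrow0$. By the definition of $\cE$, the entries of $g$ and $P/\eta$ near a typical site tend in probability to those of $\Re G$ and $c_\varepsilon M$.

Call $x$ \emph{bad} if $P(x,x)>\beta\eta$, or if $x$ is within $\operatorname{diam}\Lambda$ of the boundary. Put
\[
\delta(\beta)=\Big[\sum_{x\text{ bad}}P(x,x)\Big],\qquad h(\kappa)=\kappa^{-1}\EE\min(1,\kappa^2|G(0,0)|^2).
\]
Recall that $G(0,0)=1/(V_0-\zeta)$, with $\Im\zeta>0$ by Lemma \ref{rellich}. Since $P\leqslant C_\varepsilon\eta\Im G_L^\eta$, integration over $V_0$ gives $\delta(\beta)\leqslant C_\varepsilon\PP(\Im\zeta\leqslant C_\varepsilon/\beta)$. It also gives $h(\kappa)\leqslant\EE\min(C,\kappa/(\Im\zeta)^2)$. So $\delta(\beta)\to0$ as $\beta\to\infty$, and $h(\kappa)\to0$ as $\kappa\to0$.

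Let $F_0$ be $F$ with the columns at bad sites set to zero. Put $J=\eta^{-1/2}F^*P$ and $J_0=\eta^{-1/2}F_0^*P$. We pass from $X$ to $J_0DJ_0^*$ by four changes, and record $[\Delta]$ for each. Below, $o(1)$ refers to sending the mutual distances of the points of $\Lambda$ to infinity.
\begin{itemize}
\item Remove the spectrum within $\varepsilon\eta$ of $E$. The rank bound and (\ref{weg}) give $C\varepsilon$.
\item Remove the entries of $F^*gF$ between different blocks. This costs at most $[\eta^2\tr g^2]\leqslant C\varepsilon$.
\item Remove the diagonal blocks of $F^*gF$. This costs $(\kappa m)^{-1}\EE\Delta(\kappa\Re G_\Lambda)$, which is at most $h(\kappa)+o(1)$ by Lemma \ref{rellich}(a).
\item Replace what is left, $JDJ^*$, by $J_0DJ_0^*$. We have $\|D\|\leqslant1/\varepsilon$, $[\|J\|_2^2]\leqslant C/\varepsilon$ and $[\|J-J_0\|_2^2]\leqslant\delta$. The trace norm bound gives $C\varepsilon^{-3/2}\delta^{1/2}$.
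\end{itemize}

Given $V$, the matrix $J_0^*J_0$ is a sum of independent terms, with mean $P\one_{\rm good}P$. Computing the variance, and using Lemma \ref{rellich}(a) again, we get
\[
\big[\|J_0^*J_0-P\|_2^2\big]\leqslant\delta+\frac\kappa m\sum_{a,a'\in\Lambda}\EE\min\big(\beta^2,c_\varepsilon^2M(a,a')^2\big)\leqslant\delta+\kappa\beta^2+o(1).
\]
Write $J_0=U|J_0|$, with $U$ an isometry from the range of $P$ into a possibly enlarged space. For $s\geqslant0$, both $|s-1|$ and $(s-1)^2$ are at most $|s^2-1|$. So every operator $Y$ on the range of $P$ satisfies
\[
\|J_0YJ_0^*-UYU^*\|_2\leqslant3\|Y\|\,\|J_0^*J_0-P\|_2 .
\]
Apply this to $Y=D$ and to $Y=\phi(D)=\eta G_L^\eta P$. Since $\phi(UDU^*)=U\phi(D)U^*$, (\ref{lip}) yields
\begin{equation}\label{step3}
\big[\|\phi(X)-F_0^*G_L^\eta PF_0\|_2^2\big]\leqslant C\Big(\varepsilon+h(\kappa)+\frac{\delta^{1/2}}{\varepsilon^{3/2}}+\frac{\delta+\kappa\beta^2}{\varepsilon^2}\Big)+o(1).
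\end{equation}

\emph{Step 4: averaging over the blocks.} The function $u$ does not depend on the selection. So, given $V$, the mean of $\|F_0^*G_L^\eta PF_0\|_{(3T)}^2$ is at least the part of $\eta^2\|G_L^\eta P\|_{(3T)}^2$ coming from good $x,y$ with $x-y\notin\Lambda-\Lambda$. The remaining good pairs contribute at most $\eta^2m^2\beta^2N$. Bad sites contribute at most $2\sum_{x\text{ bad}}P(x,x)$. Finally $[\eta^2\|G_L^\eta(1-P)\|_2^2]\leqslant C\varepsilon$ by (\ref{weg}).

Thus $[\eta^2\|G_L^\eta\|_{(3T)}^2]$ is bounded by a constant times the sum of the right sides of (\ref{step2}) and (\ref{step3}). This is arbitrarily small if we choose, in this order, $\varepsilon$, $\beta$, $\kappa$, $m$, the points of $\Lambda$, and $T$.
\end{proof}

\subsection{The local limit}

Let $x$ be uniform in $B_L$. By (\ref{weg}) and Lemma \ref{local}, the triples $(\tau_xV,\tau_x\cG_L,\psi(x+\cdot)/\psi(x))$ are tight. Let $(V,\cG,\psi)$ be any limit in law. With $\psi$ taken up to a scalar, it is stationary and resampling invariant. The field $\psi$ is a solution without zeros, and $\cG(y,y')\neq0$ for neighbours $y,y'$.

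\begin{proposition}[Distant sources give Gaussian waves]\label{far}
Almost surely $0<\langle\psi^2\rangle<\infty$. With an independent fair sign, $\chi=\pm(\bar m/\langle\psi^2\rangle)^{1/2}\psi$ is stationary. Given $V$ and $\cI$, it is a Gaussian wave.
\end{proposition}

\begin{proof}
With $u=\log|\psi|$, consider the measures on $\R$
\[
\mathcal K_\eta(x,x';d\ell)=\eta\sum_y\Re\big(G^\eta(x,y)\overline{G^\eta(x',y)}\big)\,\delta_{u(y)}(d\ell).
\]
They take values in non-negative kernels, have total mass $\Im G^\eta$, and satisfy $(H-E)\mathcal K_\eta\to0$ entrywise. By Theorem \ref{harnack} and Fatou's lemma they are tight as $\eta\downarrow0$. Let $\mathcal K$ be a limit in law, taken jointly with $(V,G,\cG,\psi)$. Its total mass is $M$.

Fix $s\in\mathbb Q$. Adjoin a uniform phase $\alpha$, on which $\tau_x$ acts by $\alpha\mapsto\alpha+su(x)$. The kernel $\int(1+\cos(s\ell+\alpha))\,\mathcal K(d\ell)$ is then covariant. By Corollary \ref{scalar} it is a multiple of $M$. So the probability measures $\mathcal K(x,x;\cdot)/M(x,x)$ have the same Fourier transform for all $x$, and coincide. If $\ell_0$ is their smallest median, then $\pm e^{-\ell_0}\ps$ is a stationary solution.

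It is tempered. Indeed, by Lemma \ref{local} the variables $u(x)/|x|_1$ are uniformly integrable, being averages of nearest neighbour increments. By the stationarity just proved they tend to zero in probability. So $\EE|u(x)|=o(|x|)$. Theorem \ref{rigid} now applies, and $Q>0$ because $\psi(0)\neq0$.
\end{proof}

\section{The law of the Green function}\label{sec5}

We keep the limit $(V,\cG,\chi)$. The plan is to open the sample at many distant sites. We will see that this turns $\cG$ into $G$, and that the change is a quadratic form in Gaussian waves.

\subsection{A real Green function does not decay}

\begin{lemma}[No real imitation of $M$]\label{real}
In a resampling invariant system with Green function $\Gamma$, let $w\geqslant0$ be a random variable and $\cA$ an event on which $\Gamma(0,0)$ is real. Suppose that $\one_\cA$ and $\one_\cA w/|\Gamma(0,0)|^2$ are unchanged by resampling at $0$, and that $\EE[w\one_\cA\mid V]=\PP(\cA)M(0,0)$. Then $\PP(\cA)=0$.
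\end{lemma}

\begin{proof}
The number $s=V_0-1/\Gamma(0,0)$ is also unchanged by resampling. Condition on $V$ off $0$. By (R1), the hypothesis says that for some positive measure $\mu$ on $\R$,
\[
\int\frac{\mu(ds)}{(v-s)^2}=\frac{\PP(\cA)\Im\zeta}{(v-\zeta)(v-\bar\zeta)}
\]
for $v$ in a set of positive measure. Here $G(0,0)=1/(V_0-\zeta)$ and $\Im\zeta>0$. The left side is holomorphic for $\Im v>0$. By dominated convergence it takes the stated values as non-tangential limits. By the Luzin--Privalov theorem the identity extends to the upper half plane. There the right side has a pole, unless $\PP(\cA)=0$.
\end{proof}

Call a function $f$ on $\Z^d$ \emph{flat} if $\langle f\rangle$ exists and
\[
\lim_{r\to\infty}\limsup_{R\to\infty}\ a_R\big(|a_rf-\langle f\rangle|\big)(0)=0 .
\]
Flat functions form a vector space. By Theorem \ref{rigid} and the ergodic theorem, the product of two tempered stationary solutions is almost surely flat.

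\begin{proposition}[Columns have positive intensity]\label{col}
Almost surely $\cG(\cdot,0)^2$ is flat, and its mean is positive.
\end{proposition}

\begin{proof}
Resample twice, independently, at $0$. The squares of $\chi$ and of $\chi-t_j\chi(0)\cG(\cdot,0)$, $j=1,2$, are flat. Since $t_1,t_2$ are distinct and non-zero, $\cG(\cdot,0)^2$ is a linear combination of these three squares.

Let $\cA_x=\{\langle\cG(\cdot,x)^2\rangle=0\}$, and let $e$ be a neighbour of $0$. On $\cA_0\setminus\cA_e$, resampling at $e$ adds a non-zero multiple of $\cG(\cdot,e)$ to $\cG(\cdot,0)$, and so destroys $\cA_0$. By (R2), $\PP(\cA_0\setminus\cA_e)=0$. Hence $\cA_0\in\cI$.

On $\cA_0$, resampling at $0$ preserves the normalization of $\chi$, and therefore the ratio $|\chi(0)/\cG(0,0)|$. By Proposition \ref{far}, Lemma \ref{real} applies with $w=\chi(0)^2$. Thus $\PP(\cA_0)=0$.
\end{proof}

\subsection{Opening the sample}

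Let $y_0,y_1,\dots$ be uniform in $B_R$, independent of each other and of $(V,\cG)$. Put $g=(\cG(y_i,y_j))_{1\leqslant i,j\leqslant m}$ and
\[
\Gamma^m=\cG+i\sum_{j,l=1}^m\cG(\cdot,y_j)\,\big((1-ig)^{-1}\big)_{jl}\,\cG(y_l,\cdot).
\]
This is the Green function with unit absorption at $y_1,\dots,y_m$. It is a limit of the Green functions of Section \ref{sec2}. So its entries and $1/\Gamma^m(x,x)$ are tight, uniformly in $m$ and in large $R$. A direct computation gives
\begin{equation}\label{ward}
\Im\Gamma^m(x,x')=\sum_{j=1}^m\Gamma^m(x,y_j)\overline{\Gamma^m(x',y_j)} .
\end{equation}

Move the origin to $y_0$ and let $R\to\infty$ along a subsequence. We obtain a stationary, resampling invariant system which carries $(V,\cG)$, the translation invariant matrix $g$, and the limits $\psi_j$ of $\cG(\cdot,y_j)$. We still write $\Gamma^m$ for the limit kernel. The $\psi_j$ are stationary solutions, tempered by (\ref{weg}). By Theorem \ref{rigid},
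\begin{equation}\label{quad}
\Gamma^m-\cG=\sum_{a,b}C_{ab}\,\gamma_a\otimes\gamma_b ,
\end{equation}
where the symmetric matrix $C$ is $\cI$-measurable, and the $\gamma_a$ are independent Gaussian waves given $V$ and $\cI$. By Proposition \ref{col}, $\langle\psi_j^2\rangle$ has the law of $\langle\cG(\cdot,0)^2\rangle>0$. Hence $\psi_j(0)\neq0$ almost surely.

\begin{lemma}[Opening restores decay]\label{null}
The mean $\varepsilon_m=\langle|\Gamma^m(\cdot,0)|^2\rangle$ exists, and tends to zero in probability as $m\to\infty$.
\end{lemma}

\begin{proof}
Resampling $\psi_j$ at $0$ shows that $\psi_j\cG(\cdot,0)$ is flat. So the mean exists.

Return to finite $R$. Put $y=y_{m+1}$ and $\ell(f)=a_rf(y_0)-a_rf(y)$. Limits are taken in probability, first as $R\to\infty$ and then as $r\to\infty$. By flatness and stationarity, $\ell(\cG(\cdot,y_i)^2)\to0$ for $0\leqslant i\leqslant m$. By resampling at $y_j$, $j\neq i$, the same holds for the square of
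\[
\cG(\cdot,y_i)-t\,\cG(y_i,y_j)\cG(\cdot,y_j).
\]
The coefficient $t\,\cG(y_i,y_j)$ and its inverse are tight, because $\psi_j(0)\neq0$. Hence $\ell(\cG(\cdot,y_i)\cG(\cdot,y_j))\to0$ for all $0\leqslant i,j\leqslant m$, and so $\ell(|\Gamma^m(\cdot,y_0)|^2)\to0$.

Thus $\varepsilon_m$ has the law of $\langle|\varphi|^2\rangle$, where $\varphi$ is a limit of $\Gamma^m(y+\cdot,y_0)$. Theorem \ref{rigid} applies to $(\Re\varphi,\Im\varphi)$. So it suffices to show that $\varphi(0)\to0$ in probability as $m\to\infty$. Now
\[
\Gamma^m(y,y_0)=(1-i\Gamma^m(y,y))\,\Gamma^{m+1}(y,y_0).
\]
By (\ref{ward}), $|\Gamma^{m+1}(y,y_0)|^2$ is one of $m+1$ exchangeable non-negative terms with a tight sum. This proves the claim.
\end{proof}

\begin{proposition}[The opened sample is the infinite medium]\label{open}
For all $x,y$, $\Gamma^m(x,y)-G(x,y)\to0$ in probability as $m\to\infty$.
\end{proposition}

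\begin{proof}
Diagonalize $\Im C$, so that $\Im\Gamma^m=\sum_a\mu_a\gamma_a\otimes\gamma_a$ with $\mu_a\geqslant0$. Put
\[
c_m=\sum_a\mu_a=\bar m^{-1}\langle x\mapsto\Im\Gamma^m(x,x)\rangle>0,\qquad w_m=\Im\Gamma^m(0,0)/c_m .
\]
Given $V$ and $\cI$, the variable $w_m/M(0,0)$ has mean $1$ and second moment at most $3$. By the Paley--Zygmund inequality, $c_m$ is tight. Also
\[
\bar m\sum_a\mu_a^2\gamma_a(0)^2=\langle(\Im\Gamma^m(\cdot,0))^2\rangle\leqslant\varepsilon_m ,
\]
so the same inequality gives $\sum\mu_a^2\to0$ in probability. Therefore $\Im\Gamma^m-c_mM\to0$ entrywise.

Under resampling at $0$, formulas (\ref{res}) and (\ref{ward}) and the triangle inequality give
\[
\big|\sqrt{c'_m/c_m}-1\big|\leqslant|t|\,(\varepsilon_mw_m/\bar m)^{1/2}\longrightarrow0 .
\]
Let $(V,G,\Gamma,c,w)$ be a joint limit in law. Then $\Im\Gamma=cM$ and $\EE[w\mid V,c]=M(0,0)$, and $c$ is independent of $V$. The law is resampling invariant, with $c$ and $w/|\Gamma(0,0)|^2$ unchanged. Lemma \ref{real} with $\cA=\{c=0\}$ shows that $c>0$ almost surely.

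Write $\Gamma(0,0)=1/(V_0-\zeta_1)$. Resampling in the identity $\Im\Gamma(0,0)=cM(0,0)$ gives
\[
\frac{\Im\zeta_1}{|v-\zeta_1|^2}=c\,\frac{\Im\zeta}{|v-\zeta|^2}
\]
for infinitely many real $v$. Hence $\zeta_1=\zeta$ and $c=1$. So $\Gamma-G$ is real and vanishes on the diagonal. Resampling at $0$ divides $(\Gamma-G)(x,0)$ by the non-real number $1+\lambda G(0,0)$, and the result is still real. Hence $\Gamma=G$.
\end{proof}

\subsection{From orthogonal to unitary invariance}

\begin{proof}[Proof of Theorem \ref{thmA}]
It suffices to identify the law of the limit $(V,\cG)$. Suppose first that $M_\Lambda$ is invertible. We may assume $0\in\Lambda$. By (\ref{quad}), the matrix $M_\Lambda^{-1/2}(\cG-\Re\Gamma^m)_\Lambda M_\Lambda^{-1/2}$ is independent of $V$, and its law is invariant under orthogonal conjugation. By Proposition \ref{open}, the same is true of
\[
K=M_\Lambda^{-1/2}(\cG-\Re G)_\Lambda M_\Lambda^{-1/2}.
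\]

The real symplectic group acts on symmetric matrices by $Z\mapsto(aZ+b)(cZ+d)^{-1}$. The stabilizer of $i\cdot1$ consists of the elements with $d=a$, $c=-b$ and $a+ib$ unitary. We identify it with $U(n)$. It acts transitively on the Lagrangian Grassmannian, which compactifies the real symmetric matrices. Its unique invariant probability measure there has density proportional to $\det(1+K^2)^{-(n+1)/2}$. The elements of $U(n)$ which preserve the law of $K$ form a closed subgroup $\mathcal U$ containing $O(n)$. We show that $\mathcal U=U(n)$.

Resampling at $0$ acts on both $\cG_\Lambda$ and $G_\Lambda$ by the symplectic map $Z\mapsto Z(1+\lambda\delta_0\delta_0^*Z)^{-1}$. Compose it with the affine normalizations belonging to $V$ and $V'$. We obtain a symplectic map which depends only on $(V,V')$, sends $K$ to $K'$, and fixes $i\cdot1$. Given $(V,V')$, both $K$ and $K'$ have the law of $K$, by exchangeability. So this map is almost surely an element $U$ of $\mathcal U$.

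Its block $c=-\Im U$ equals $\lambda(M'_\Lambda)^{1/2}\delta_0\delta_0^*M_\Lambda^{1/2}$, which has rank one. Every unitary matrix has the form $O_1DO_2$, with $O_1,O_2$ orthogonal and $D$ diagonal. So $\mathcal U$ contains $\operatorname{diag}(e^{i\theta},1,\dots,1)$, where
\[
|\sin\theta|=\frac{|\lambda|\,M(0,0)}{|1+\lambda G(0,0)|}.
\]
This takes uncountably many values. Hence $\mathcal U$ contains all diagonal unitary matrices, and $\mathcal U=U(n)$.

For general $\Lambda$, the kernel $\cG-\Re G$ solves the homogeneous equation in each variable. By Lemma \ref{rellich}(c) it vanishes on $\ker M_\Lambda$. It is therefore determined by its restriction to a maximal subset of $\Lambda$ on which $M$ is invertible. Such a subset can be chosen deterministically, by Lemma \ref{rellich}(b). Compressions of a matrix Cauchy law are again matrix Cauchy \cite{Br}, so (\ref{cauchy}) follows.
\end{proof}

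\section{Eigenfunctions}\label{sec6}

\begin{proof}[Proof of Theorem \ref{thmB}]
The spectrum of $H_L$ is almost surely simple, and $\partial E_j/\partial V_y=\psi_j(y)^2$. Let $s_y=V_y-1/\cG_L(y,y)$. This is the value of $V_y$ which makes $E$ an eigenvalue, and the eigenfunction is then $\cG_L(\cdot,y)$. Let $\Phi(E,V,\psi)\geqslant0$ be invariant under scaling of $\psi$. Changing variables from $V_y$ to $E_j$ gives the spectral averaging formula
\begin{equation}\label{avg}
\EE\sum_j\psi_j(y)^2\,\Phi(E_j,V,\psi_j)=\int\EE\Big[\rho(s_y)\,\Phi\big(E,V|_{V_y=s_y},\cG_L(\cdot,y)\big)\Big]dE .
\end{equation}

For (\ref{berry1}), let $\Phi$ be the absolute value appearing there, times $\one_I(E)$, and average (\ref{avg}) over $y$. Fix $E\in I$. By Proposition \ref{far}, $\cG_L(\cdot,y)$ seen from a uniform site converges, up to a scalar, to $\gamma_E$, uniformly in non-boundary $y$. Since $(V,\gamma_E)$ is ergodic, the spatial average of $F$ tends to $\bar F(E)$ in probability. Dominated convergence gives (\ref{berry1}).

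For (\ref{berry2}), take $y=x$ in (\ref{avg}). The formula holds for any density of $V_y$. With $\Phi=1$ it shows that $E\mapsto s_y$ preserves Lebesgue measure. So we may approximate $\rho$ in $L^1$ by continuous functions and apply Theorem \ref{thmA}. The limit is
\[
\int_I\EE\big[\rho(s)F(V|_{V_0=s},\varphi)\big]dE,\qquad s=V_0-\frac1{\cG(0,0)},\qquad\varphi=\frac{\cG(\cdot,0)}{\cG(0,0)}.
\]
The law of $(s,\varphi)$ given $V$ does not depend on $V_0$. By (\ref{cauchy}), $s$ has density $\Im\zeta/(\pi|s-\zeta|^2)$. This is $M(0,0)/\pi$ for the medium with $V_0=s$.

To find the law of $\varphi$ given $s$, take $\Lambda\ni0$ with $M_\Lambda$ invertible. Write $M_\Lambda=\mathsf L\mathsf L^*$, with $\mathsf L$ lower triangular and $0$ as the first index. Then $\cG_\Lambda=\Re G_\Lambda+\mathsf LK\mathsf L^*$ in law. Let $(a,b)\in\R\times\R^{n-1}$ be the first column of $K$. Integrate $|\det(K+i)|^{-n-1}$ over the remaining block, using the Schur complement. We find that $\beta=b/\sqrt{1+a^2}$ is independent of $a$, with density proportional to
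\[
(1+|\beta|^2)^{-(n+2)/2}.
\]
This is also the law of $(g_2,\dots,g_n)/g_1$, for independent standard normal $g_i$ weighted by $g_1^2$.

So the law of $\varphi$ given $s$ is continuous in $s$. The value $s=V_0$ corresponds to $a=\infty$, where $\varphi|_\Lambda=\mathsf L(1,\pm\beta)/\mathsf L_{11}$. This has the law of $\gamma/\gamma(0)$ weighted by $\gamma(0)^2/M(0,0)$. Multiplying by $\rho(s)M(0,0)/\pi$ and integrating over $s$ gives (\ref{berry2}). The argument also allows $F$ to depend measurably on $E$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corC}]
Expand in Fourier series in $k$. The Gaussian factor is summable, so it suffices to treat a single difference $p-q=y$. Write $\psi=\psi_j$, let $c_y=\EE M(0,y)/\bar m$ at the energy $E_j$, and put
\[
e=\big|a_r\big(\psi\,\psi(\cdot+y)-c_y\psi^2\big)\big|,\qquad f=a_r(\psi^2).
\]
A shift by $z$ changes $w$ by $O(|z|/\sigma_x)$ in $L^1$. So the $L^1$ norm in question is at most $\sum_xe(x)+O((r+|y|)/\sigma_x)$. Since $e\leqslant2f+|f(\cdot+y)-f|$,
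\[
\sum_xe(x)\leqslant\sum_x\psi(x)^2\,a_r\big(\min(2,e/f)\big)(x)+O(|y|/r).
\]
We apply (\ref{berry2}) to the last sum. For the Gaussian wave, $e/f\to0$ as $r\to\infty$ by the ergodic theorem. Letting $L\to\infty$, then $\sigma_x\to\infty$, and then $r\to\infty$ proves the corollary.
\end{proof}

\end{document}
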